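\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\renewcommand{\theprop}{\Alph{prop}}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\inv}{^{-1}}
\newcommand{\fhi}{\varphi}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A Gelfand pair is Wiener if and only if it is amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

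\begin{document}
\begin{abstract}
We determine which Gelfand pairs $(G,K)$ satisfy Wiener's Tauberian theorem: $G$ is a Wiener group exactly when it is amenable, and this happens exactly when it has subexponential growth.

The proof also shows that every locally compact group of subexponential growth is Wiener, and that no non-amenable group with a co-compact amenable subgroup is.
\end{abstract}
\maketitle
\thispagestyle{empty}

Wiener's Tauberian theorem states that each proper closed ideal of $L^1(\RR)$ is annihilated by a character. For an arbitrary locally compact group $G$, the statement becomes a property that may or may not hold.

\begin{defi*}
The group $G$ is \textbf{Wiener} if each proper closed two-sided ideal of $L^1(G)$ is annihilated by an irreducible unitary representation. Equivalently, no such ideal is dense in $C^*(G)$.
\end{defi*}

The problem of recognising Wiener groups goes back to Leptin~\cite{Leptin}; see also~\cite{Palmer}. Abelian groups are Wiener, and so are compactly generated groups of polynomial growth by a theorem of Losert~\cite{Losert}. Non-compact connected semi-simple Lie groups are not, as Duflo showed in the appendix to~\cite{Leptin}. Amenability is not sufficient either, for Leptin and Poguntke~\cite{LP} found a four-dimensional solvable Lie group that is not Wiener.

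The natural common ground of abelian and semi-simple harmonic analysis is the class of Gelfand pairs. Write $\sM$ for the convolution algebra of bounded Radon measures on $G$, and $\kappa\in\sM$ for the Haar probability measure of a compact subgroup $K$. Then $(G,K)$ is a \textbf{Gelfand pair} when the algebra $\kappa\sM\kappa$ is commutative. Monod~\cite{Monod} proved that every Gelfand pair has an Iwasawa decomposition: \emph{there is a closed amenable subgroup $P<G$ with $G=KP$.}

Carter and White~\cite{CW} recently brought this decomposition to bear on the Wiener property. They proved that a non-amenable $G$ is not Wiener \emph{provided} that one of its non-unitary representations on $L^2(G/P)$ is irreducible and has a spherical coefficient which is not positive definite. They checked this for non-compact closed end-transitive automorphism groups of locally finite graphs with infinitely many ends, answering a question from~\cite{Palmer}, and for non-abelian split reductive groups over non-Archimedean local fields. The general non-amenable case was left open. As for amenable Gelfand pairs, connected Lie groups can be handled by structure theory~\cite{BJR,Vinberg} and Losert's theorem, but we know of no published result for general $G$.

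We settle both cases. Denote Haar measure by $|\cdot|$, and say that $G$ has \textbf{subexponential growth} if $|V^n|^{1/n}\to 1$ for every compact identity neighbourhood $V$. Compact generation is not assumed.

\begin{thm*}
For any Gelfand pair $(G,K)$, the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $G$ is Wiener.
\item $G$ is amenable.
\item $G$ has subexponential growth.
\end{enumerate}
\end{thm*}

The implication (iii)$\Rightarrow$(i) holds for all locally compact groups (Proposition~\ref{prop:wiener}), which extends the Wiener part of Losert's theorem. The argument for (i)$\Rightarrow$(ii) also reaches beyond Gelfand pairs:

\begin{cor}\label{cor:coco}
A Wiener group with a co-compact amenable subgroup is amenable.
\end{cor}

\noindent
For example, a non-amenable reductive group over a local field is never Wiener, whether or not it is split, since a minimal parabolic subgroup is co-compact and amenable.

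\begin{rem*}
We use commutativity twice. In the non-amenable case it enters through Monod's theorem. In the amenable case we apply it to subsets of $G$, together with a lemma of Petridis~\cite{Petridis}. An Iwasawa decomposition alone would not suffice there: any amenable group has one, with $K$ trivial, and this includes the example of Leptin and Poguntke.
\end{rem*}

There is a counterpart for the \textbf{spherical functions} of $(G,K)$, that is, the non-zero continuous solutions of $\int_K\fhi(xky)\,dk=\fhi(x)\fhi(y)$. The bounded ones form the spectrum of the commutative algebra $\kappa L^1(G)\kappa$, whereas Fourier inversion involves only positive definite ones.

\begin{cor}\label{cor:sph}
All bounded spherical functions of a Gelfand pair $(G,K)$ are positive definite if and only if $G$ is amenable.
\end{cor}

\noindent
Positive definiteness was obtained in~\cite{BJR} for pairs built on nilpotent Lie groups. Under a growth \emph{assumption} it is known even for commutative hypergroups~\cite{Vogel}. The new point is that amenability supplies the growth condition.

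\medskip
\emph{Proof of the Theorem.}
We prove (i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Rightarrow$(i), with one proposition for each step. Convolution is written as juxtaposition.

Suppose first that $G$ is not amenable, and write $G=KP$ as in Monod's theorem. There is no $G$-invariant probability measure on $G/P$, since a group with an amenable subgroup of finite covolume is amenable. Hence the next statement applies, with a single $K$-orbit, and gives (i)$\Rightarrow$(ii).

\begin{prop}\label{prop:nonwiener}
Let $G$ be a locally compact group, $P<G$ a closed subgroup and $K<G$ a compact subgroup with finitely many orbits in $G/P$. If $G/P$ has no $G$-invariant probability measure, then $G$ is not Wiener.
\end{prop}

The representations used below are those of~\cite{CW}. We avoid the question of their irreducibility by passing to a subquotient and examining one $K$-type at a time.

\begin{proof}
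Choose a quasi-invariant probability measure $\nu$ on the compact space $G/P$ whose Radon--Nikod\'ym cocycle $c(g,x)=\frac{d(g\nu)}{d\nu}(x)$ is continuous and positive~\cite[\S2.6]{Folland}. After averaging, we can take $\nu$ to be $K$-invariant. For $z\in\CC$ set
\[
(\pi_z(g)v)(x)=c(g,x)^z\,v(g\inv x).
\]
If $0<\re z<1$, this is a continuous isometric representation on $L^p(G/P,\nu)$, where $1/p=\re z$. The group $K$ acts by plain translations and has finitely many orbits. By the Peter--Weyl theorem, all its isotypic components are therefore finite-dimensional. In particular, the space $V$ of $K$-invariant functions has finite dimension; it does not depend on $z$.

We first find a self-adjoint element with a non-real eigenvalue. The unitary representation $\pi_{1/2}$ has no invariant vector $v\neq0$, because $|v|^2\nu$ would be an invariant finite measure. As $\dim V<\infty$, some finite subset of $G$ already has no common non-zero fixed vector in $V$. Let $f=f^*\in C_c(G)$ be a bi-$K$-invariant probability density whose support contains that subset. By strict convexity, $\pi_{1/2}(f)$ fixes no non-zero vector of $V$. On the other hand, $\pi_0(f)$ fixes the constants. Thus the entire function
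\[
z\longmapsto\det\bigl(1-\pi_z(f)|_V\bigr)
\]
vanishes at $0$ but not at $1/2$. Being non-constant, it takes a non-real value at some $z$ with $0<\re z<1$. Fix this $z$; then $\pi_z(f)|_V$ has a non-real eigenvalue. From now on we regard $L^p(G/P,\nu)$ as an $\sM$-module via $\pi_z$.

Next, we construct the ideal. The algebra $\sA=\kappa\sM\kappa$ acts on $V$. Choose a simple subquotient $U=V_1/V_0$ on which $f$ has a non-real eigenvalue. By Burnside's theorem, $\sA$ maps onto $\End(U)$. Define closed $\sM$-modules
\[
E_1=\overline{\operatorname{span}}\,\sM V_1,\qquad
E_0=\{v\in E_1:\kappa mv\in V_0\ \text{ for all } m\in\sM\},\qquad
W=E_1/E_0 .
\]
We have $\kappa E_1=V_1$ and $\kappa E_0=V_0$, so that $\kappa W=U$. Moreover, $\sM U$ spans a dense subspace of $W$, and for each $w\neq0$ in $W$ there is $m\in\sM$ with $\kappa mw\neq0$. Let $J$ be the annihilator of $W$ in $\sM$ and put $I=J\cap L^1(G)$. This is a closed two-sided ideal of $L^1(G)$. It is proper because $W$ is a non-zero continuous representation.

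We claim that the following holds for each irreducible representation of $K$, with associated isotypic idempotent $e\in\sM$:
\begin{equation}\label{eq:type}
e\in J+\operatorname{span}\sM\kappa\sM .
\end{equation}
The space $eW$ is finite-dimensional. It is therefore spanned by the vectors $emu$ with $m\in\sM$ and $u\in U$. Its dual is spanned by the functionals $w\mapsto\ell(\kappa m'w)$ with $m'\in\sM$ and $\ell\in U^*$, since these separate points. Given $u$ and $\ell$, pick $a\in\sA$ acting on $U$ as $\ell(\cdot)u$. Then $emam'e$ acts on $eW$ as $w\mapsto\ell(\kappa m'w)\,emu$. Such operators span $\End(eW)$. Hence some linear combination of the elements $emam'e$ acts on $W$ exactly as $e$ does, which proves~\eqref{eq:type}.

Suppose now that an irreducible unitary representation $\sigma$ annihilates $I$. Since $J\,L^1(G)\subseteq I$, it also annihilates $J$. If $\sigma(\kappa)$ were zero, then~\eqref{eq:type} would give $\sigma(e)=0$ for every $K$-type, which is absurd. So $\sA$ acts unitally on the non-zero range of $\sigma(\kappa)$. This action factors through the simple algebra $\sA/(\sA\cap J)\cong\End(U)$. Consequently, every eigenvalue of $f$ on $U$ is an eigenvalue of $\sigma(f)$. But $\sigma(f)$ is self-adjoint, a contradiction.
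\end{proof}

For (ii)$\Rightarrow$(iii), recall that the group of a Gelfand pair is unimodular~\cite[\S6.1]{vanDijk}. Comparing the supports of $\kappa\delta_x\kappa\delta_y\kappa$ and $\kappa\delta_y\kappa\delta_x\kappa$ gives $KxKyK=KyKxK$. Therefore
\begin{equation}\label{eq:comm}
XA=AX\qquad\text{for all bi-$K$-invariant subsets } X,A\subseteq G .
\end{equation}
This forces the rate of growth to coincide with an isoperimetric constant.

\begin{prop}\label{prop:growth}
Let $(G,K)$ be a Gelfand pair and $A\subseteq G$ a non-empty, open, relatively compact, bi-$K$-invariant set. Then
\[
\lim_{n\to\infty}|A^n|^{1/n}=\inf_F\frac{|FA|}{|F|},
\]
where $F$ ranges over the compact sets of positive measure.
\end{prop}

When $G$ is amenable, the infimum is $1$. This is the F\o lner condition in the form due to Emerson and Greenleaf~\cite{EG}, moved to the right-hand side by unimodularity. Every compact set lies in some such $A$, so the Proposition implies (ii)$\Rightarrow$(iii).

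\begin{proof}
Let $\beta$ be the infimum. As $A$ is open, $\overline{A^n}A=A^{n+1}$. Thus $|A^{n+1}|\geq\beta|A^n|$ and $\liminf|A^n|^{1/n}\geq\beta$.

Conversely, let $\alpha>\beta$ and choose $F$ with $|FA|<\alpha|F|$. The closed subsets of $KFK$, including the empty set, form a compact space for the Vietoris topology. On this space, consider
\[
\Phi(X)=\alpha|X|-|XA| .
\]
The function $|X|$ is upper semi-continuous by outer regularity. The function $|XA|$ is lower semi-continuous by inner regularity: since $A$ is open, a compact subset of $XA$ remains inside $X'A$ for all $X'$ close to $X$. Hence $\Phi$ is upper semi-continuous. Its maximisers form a non-empty closed family, and the maximum is at least $\Phi(F)>0$.

Since $(X\cup Y)A=XA\cup YA$ and $(X\cap Y)A\subseteq XA\cap YA$, we have
\[
\Phi(X\cup Y)+\Phi(X\cap Y)\geq\Phi(X)+\Phi(Y).
\]
So a finite union of maximisers is a maximiser. These unions form an increasing net, which converges to the closure of the union of all maximisers. There is thus a \emph{largest} maximiser $X$, and it is non-empty. Left and right translations by $K$ preserve both $KFK$ and $\Phi$. It follows that $X$ is bi-$K$-invariant.

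We now show that
\begin{equation}\label{eq:petridis}
|CXA|\leq\alpha|CX|
\end{equation}
for every finite set $C\subseteq G$, by the induction of Petridis~\cite{Petridis}. The empty set is trivial. Let $C=C'\cup\{c\}$ and consider the closed set $Z=X\cap c\inv C'X$. Then $|CX|-|C'X|=|X|-|Z|$ and $cZA\subseteq C'XA$. Using $\Phi(Z)\leq\Phi(X)$, we obtain
\[
|CXA|-|C'XA|\leq|XA|-|ZA|\leq\alpha\bigl(|X|-|Z|\bigr)=\alpha\bigl(|CX|-|C'X|\bigr),
\]
which completes the induction.

Any compact subset of $A^nXA$ is covered by finitely many of the open sets $cXA$ with $c\in A^n$. By inner regularity, \eqref{eq:petridis} therefore holds for $C=A^n$. Together with~\eqref{eq:comm}, this gives
\[
|A^{n+1}X|=|A^nXA|\leq\alpha|A^nX| .
\]
As $X$ is non-empty and $G$ is unimodular, we conclude that $|A^n|\leq|A^nX|\leq\alpha^{n-1}|AX|$. Finally, let $\alpha$ decrease to $\beta$.
\end{proof}

The last step does not involve $K$.

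\begin{prop}\label{prop:wiener}
Every locally compact group of subexponential growth is Wiener.
\end{prop}

We do not use that $L^1(G)$ is symmetric, which can fail even for locally finite groups~\cite{Palmer}. The substitute is that the spectral radius in any quotient of $L^1(G)$ is a semi-norm on the self-adjoint functions of compact support. The two estimates that open the proof are due to Hulanicki~\cite{Hulanicki} and Dixmier~\cite{Dixmier}. The use of subharmonicity follows Aupetit's work on symmetric algebras~\cite{Aupetit}.

\begin{proof}
Subexponential growth implies that $G$ is unimodular. Let $\lambda$ be the left regular representation, and let $f\in C_c(G)$ be supported in a compact identity neighbourhood $V$. By the Cauchy--Schwarz inequality, $\|f^k\|_1\leq|V^k|^{1/2}\|\lambda(f)\|^{k-1}\|f\|_2$. Therefore
\begin{equation}\label{eq:radius}
\lim_{k\to\infty}\|f^k\|_1^{1/k}\leq\|\lambda(f)\|\leq\|f\|_{C^*(G)} .
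\end{equation}
Let $\sS$ be the real vector space of self-adjoint elements of $C_c(G)$. Suppose $f\in\sS$ and $t\in\RR$, and put $u_t=\sum_{k\geq1}(itf)^k/k!$. The spectral theorem for $\lambda(f)$ and the inequality $|e^{itx}-1|\leq|tx|$ give $\|u_t\|_2\leq|t|\,\|f\|_2$. Let $m$ be the least positive integer with $m\geq6|t|\,\|f\|_1$. The terms with $k\leq m$ are supported in $V^m$, and for $k>m$ the $k$-th term has $L^1$-norm at most $2^{-k}$. Integrating separately over $V^m$ and its complement, we find in the unitisation of $L^1(G)$ that
\begin{equation}\label{eq:exp}
\|e^{itf}\|\leq2+|t|\,\|f\|_2\,|V^m|^{1/2}.
\end{equation}
The right-hand side is subexponential in $|t|$. Hence every $f\in\sS$ has real spectrum.

Now fix a proper closed two-sided ideal $I$ of $L^1(G)$. Let $B$ be the unitisation of $L^1(G)/I$, and write $\spec$ and $r$ for the spectrum and the spectral radius in $B$.

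\smallskip
\emph{First claim: $r$ is a semi-norm on $\sS$.} For $x,y\in\sS$ and $s,t\in\CC$, set
\[
h(s,t)=\log r\bigl(e^{i(sx+ty)}\bigr)=\max\{-\im\zeta:\zeta\in\spec(sx+ty)\}.
\]
Vesentini's theorem~\cite{Vesentini} states that the logarithm of the spectral radius of a holomorphic function is subharmonic. So $h$ is subharmonic in each variable, and it vanishes when $s$ and $t$ are both real. We use the following form of the Phragm\'en--Lindel\"of principle. If $v$ is subharmonic on $\CC$, with $v\leq a$ on $\RR$ and $\limsup_{|s|\to\infty}v(s)/|s|\leq b$ for some $b\geq0$, then $v(s)\leq a+b\,|\im s|$.

Since $h(s,t)\leq r(sx+ty)$ and $r$ is upper semi-continuous, the growth condition holds in the variable $s$ with $b=r(x)$, and in the variable $t$ with $b=r(y)$. Applying the principle in $s$ gives $h(s,t)\leq r(x)|\im s|$ for all real $t$. Applying it next in $t$ gives
\[
h(s,t)\leq r(x)\,|\im s|+r(y)\,|\im t|\qquad(s,t\in\CC).
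\]
For $s=t=\pm i$, this says that the real set $\spec(x+y)$ is bounded in absolute value by $r(x)+r(y)$. The claim follows.

\smallskip
\emph{Second claim: $r$ is not identically zero on $\sS$.} By van Dantzig's theorem, $G$ has an open subgroup $H$ which is compact modulo its identity component. Up to a compact normal subgroup and finite index, $H$ is a connected Lie group. The growth of such a group is either polynomial or exponential, by Guivarc'h~\cite{Guivarch} and Jenkins~\cite{Jenkins}. We can thus fix a compact identity neighbourhood $V\subseteq H$ and an integer $d$ with $|V^m|=O(m^d)$.

Suppose that $f\in\sS$ is supported in $V$ and that $r(f)=0$. Then $t\mapsto e^{itf}\in B$ is an entire function of exponential type zero. By~\eqref{eq:exp}, it is $O(|t|^{d+1})$ along the real axis. It is therefore a polynomial of degree at most $d+1$, again by Phragm\'en--Lindel\"of. In other words, $f^{d+2}\in I$.

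If $r$ vanished on $\sS$, this would apply to all symmetric probability densities $f\in C_c(G)$ supported in $V$. As their supports shrink to the identity, the powers $f^{d+2}$ form an approximate identity of $L^1(G)$. We would get $I=L^1(G)$, contrary to our assumption. This proves the claim.

\smallskip
By~\eqref{eq:radius} and the two claims, $r|_\sS$ extends to a non-zero continuous semi-norm $\bar r$ on the self-adjoint part of $C^*(G)$. Let $a\in I$ be self-adjoint and choose $f_n\in\sS$ converging to $a$ in $L^1(G)$. Then $r(f_n)\leq\|f_n-a\|_1\to0$, and so $\bar r(a)=0$. In particular, $\bar r(b^*b)=0$ for all $b\in I$. If $I$ were dense in $C^*(G)$, these elements $b^*b$ would be dense in the positive cone and $\bar r$ would vanish. Hence $I$ is not dense in $C^*(G)$.
\end{proof}

\noindent
This gives (iii)$\Rightarrow$(i) and completes the proof of the Theorem.\qed

\begin{proof}[Proof of Corollary~\ref{cor:coco}]
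The Wiener property passes to quotients, because $L^1(G)\to L^1(G/N)$ is a surjective $*$-homomorphism for each closed normal subgroup $N$. Let $G$ be non-amenable with a co-compact amenable subgroup. It suffices to find a quotient $G_1$ of $G$ to which Proposition~\ref{prop:nonwiener} applies. In both cases below, $G_1$ is non-amenable and $P_1<G_1$ is closed and amenable, so that $G_1/P_1$ has no invariant probability measure.

If the identity component $G^\circ$ is amenable, take $G_1=G/G^\circ$ and let $P_1$ be the closure of the image of the given subgroup. Any compact open subgroup of $G_1$ has finitely many orbits in the compact space $G_1/P_1$.

Otherwise, the quotient $S$ of $G^\circ$ by its amenable radical is a non-trivial connected semi-simple Lie group with trivial centre and no compact factor~\cite[\S3.3]{BM}. Conjugation gives a continuous homomorphism $G\to\Aut(S)$. It maps $G^\circ$ onto the group of inner automorphisms, which is open, of finite index and isomorphic to $S$. The image $G_1$ is therefore a quotient of $G$ containing $S$ with finite index. Take a classical Iwasawa decomposition $S=K_1P_1$, with $K_1$ compact and $P_1$ solvable. Then $K_1$ is transitive on each of the finitely many $S$-orbits in $G_1/P_1$.
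\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sph}]
Let $G$ be non-amenable, write $G=KP$ and return to the proof of Proposition~\ref{prop:nonwiener}. Now $V$ is the line of constants, and $\kappa\delta_g\kappa$ acts on it by the scalar
\[
\fhi_z(g)=\int_{G/P}c(g,x)^z\,d\nu(x).
\]
This is a spherical function, and $|\fhi_z|\leq1$ because $\pi_z$ is isometric. For the $z$ and the self-adjoint $f$ chosen there, $\int f\fhi_z$ is not real. So $\fhi_z$ is not positive definite.

Let $G$ be amenable and let $\fhi$ be a bounded spherical function. Integration against $\fhi$ is a character of $\kappa L^1(G)\kappa$, and is thus bounded by the spectral radius. The Theorem allows us to use~\eqref{eq:radius}, which gives
\[
\Bigl|\int f\fhi\,\Bigr|=\Bigl|\int(\kappa f\kappa)\,\fhi\,\Bigr|\leq\|\lambda(\kappa f\kappa)\|\leq\|\lambda(f)\|\qquad(f\in C_c(G)).
\]
Hence $\fhi$ defines a functional of norm at most one on $C^*_r(G)$. This functional tends to $\fhi(1)=1$ along an approximate identity of probability densities, so it is a state. Therefore $\fhi$ is positive definite.
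\end{proof}

\begin{rem*}
Proposition~\ref{prop:growth} uses only unimodularity and the commutation of \emph{sets}~\eqref{eq:comm}. Some such hypothesis is necessary: for an amenable discrete group of exponential growth, with $K$ trivial and $A$ a finite symmetric generating set, the infimum equals $1$ and the limit does not.
\end{rem*}

\end{document}
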